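\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\mathsf T}
\newcommand{\M}{\mathcal M}
\newcommand{\U}{\mathcal U}
\newcommand{\D}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Physical vacuum at low Mach number]{The compressible Euler equations with a physical vacuum boundary at low Mach number: uniform bounds and the anelastic limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We justify the anelastic approximation for an inviscid gas which is confined by a potential and meets vacuum along a free boundary. As a special case we derive the lake equations with vanishing depth from the shallow water equations with a moving shoreline. We prove:
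(i) existence of solutions, with high order bounds, on a time interval independent of the Mach number, for ill-prepared data with arbitrary vorticity;
(ii) convergence of these solutions to the anelastic flow, whose density vanishes on the boundary;
(iii) for well-prepared data, existence and convergence with a rate on any compact time interval on which the anelastic flow is smooth.

The results hold in all dimensions $d\ge2$ and for all adiabatic exponents $\gamma>1$, with no symmetry assumption. The proofs use the Eulerian method of good variables and transition operators of Disconzi, Ifrim and Tataru.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study a polytropic gas in $\R^d$, $d\geq2$, which lies in a potential well and moves slowly compared with the speed of sound. Its \emph{density} $\rho\ge0$ and \emph{velocity} $v$ solve
\[
\partial_t\rho+\dv(\rho v)=0,\qquad
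\rho(\partial_tv+v\cdot\nabla v)+\eps^{-2}\nabla\rho^{\kappa+1}=\eps^{-2}\rho\nabla b .
\]
Here $\kappa=\gamma-1>0$, the parameter $\eps\in(0,1]$ is both the Mach number and the Froude number, and $-b$ is a given smooth potential. We assume that
\[
\Omega:=\{b>0\}\ \text{ is bounded and nonempty},\qquad \nabla b\ne0\ \text{ on }\partial\Omega .
\]
Set $r=\frac{\kappa+1}{\kappa}\rho^\kappa$, $\alpha=1/\kappa$ and $D_t=\partial_t+v\cdot\nabla$. In the region $\Omega_t$ occupied by the gas, the equations become
\begin{equation}\label{euler}
D_tr+\kappa r\dv v=0,\qquad D_tv+\eps^{-2}\nabla(r-b)=0 .
\end{equation}
The boundary of $\Omega_t$ moves with the gas. We work in the \emph{physical vacuum} regime $r\approx\dist(\cdot,\partial\Omega_t)$, which is the regime of the equilibrium $(r,v)=(b,0)$. For $d=2$ and $\kappa=1$, \eqref{euler} is the shallow water system in a basin with sloping shores, and $b$ is the depth at rest.

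As $\eps\to0$ one expects the sound waves to be filtered out, leaving the \emph{anelastic equations}
\begin{equation}\label{anelastic}
\partial_tu+u\cdot\nabla u+\nabla\pi=0,\qquad \dv(b^\alpha u)=0\qquad\text{in }\Omega .
\end{equation}
For $d=2$ and $\kappa=1$ these are the \emph{lake equations}. If $u\in C^1(\overline\Omega)$, the constraint reads $u\cdot\nabla b+\kappa b\dv u=0$, so it already forces $u$ to be tangent to $\partial\Omega$.

To our knowledge this limit has not been justified for a gas with a vacuum free boundary. The obstacle is that the terms of size $\eps^{-1}$ have variable coefficients, which degenerate on a boundary that itself oscillates on the time scale $\eps$. Commuting the equations with tangential or normal derivatives creates errors of size $\eps^{-1}$, and so ties the estimates to times $t\approx\eps$. We reach times of order one. The main features of the work are as follows.

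\begin{enumerate}[label=\alph*)]
\item We prove \emph{energy estimates which are uniform in $\eps$}, all the way to the free boundary. The data may carry sound waves of unit size.
\item We \emph{construct solutions} for a general potential, by a splitting argument based on the force-free theory.
\item We prove \emph{convergence} to \eqref{anelastic}, weak for general data, and strong with a rate for well-prepared data.
\end{enumerate}

The central idea is taken from \cite{DIT} and its companion \cite{IT}. One differentiates only along the flow, and arranges the result into good variables that solve the linearized system, which needs no boundary conditions. Spatial regularity is then recovered from the vorticity and a degenerate elliptic transition operator. This scheme survives the limit $\eps\to0$ because the commutator of $D_t$ with the acoustic operator \emph{of the moving gas} is bounded uniformly in $\eps$, and because every nonlinear error in the elliptic step carries a factor $\eps$.

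\subsection{The good variables}
Let $q=(r-b)/\eps$ and $g=\nabla q$. For a vector field $w$ define
\begin{equation}\label{ops}
\Lambda w=w\cdot\nabla r+\kappa r\dv w,\qquad
(Lw)_l=\kappa\,\partial_l(r\dv w)+\partial_lw\cdot\nabla r .
\end{equation}
Then $\alpha r^{\alpha-1}\Lambda w=\dv(r^\alpha w)$ and $Lw=\nabla\Lambda w-(\nabla^2r)w$. The system \eqref{euler} is equivalent to
\begin{equation}\label{qv}
D_tq+\eps^{-1}\Lambda v=v\cdot\nabla q,\qquad D_tv+\eps^{-1}\nabla q=0 .
\end{equation}
Let $\T$ denote $\eps D_t$, acting on differential polynomials in $(q,v)$, with all time derivatives eliminated by \eqref{qv}. Thus $\T$ makes sense at a fixed time. For smooth $c=c(x)$ we have
\begin{equation}\label{rules}
\begin{gathered}
\T v=-g,\qquad \T g=-Lv-(\nabla^2b)v,\qquad \T r=-\kappa\eps r\dv v,\\
\T c=\eps v\cdot\nabla c,\qquad \T\partial_i=\partial_i\T-\eps\,\partial_iv\cdot\nabla .
\end{gathered}
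\end{equation}
The good variables are
\[
w_j=\T^jv,\qquad s_{j+1}=-\Lambda w_j,\qquad j\ge0 .
\]

\subsection{The bookkeeping scheme}
A \emph{monomial} is a product of a smooth function of $x$, nonnegative integer powers of $\eps$ and $r$, and finitely many \emph{factors}. A factor is a component of $\partial^\beta v$ or of $\partial^\beta g$. We assign an order and a derivative count as follows:
\[
\begin{array}{c|ccc}
 & \partial^\beta v & \partial^\beta g & r\\ \hline
\text{order} & 2(|\beta|-1)_+ & (2|\beta|-1)_+ & -2\\
\text{count} & (|\beta|-1)_+ & |\beta| & 0
\end{array}
\]
Both are additive over products, and both vanish for $\eps$ and for functions of $x$. This is a variant of the scheme in \cite{DIT}, normalized so that $\nabla v$ costs nothing. Let $\M(o,\nu)$ be the set of finite sums of monomials of order at most $o$ and count at most $\nu$. Using $\nabla r=\nabla b+\eps g$ and \eqref{rules} on each term of a product, one finds that $Lv\in\M(0,1)$ and
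\begin{equation}\label{calculus}
\partial:\M(o,\nu)\to\M(o+2,\nu+1),\qquad \T:\M(o,\nu)\to\M(o+1,\nu+1).
\end{equation}

\subsection{States and function spaces}
For small $\delta_0$, the flow of $\nabla b/|\nabla b|^2$ identifies a collar of $\partial\Omega$ with $\partial\Omega\times(-\delta_0,\delta_0)$, the second coordinate being $b$. Let $\U$ be the union of $\Omega$ and this collar.

A \emph{state} consists of a smooth open set $D$ with $\{b\ge\delta_0\}\subset D\Subset\U$, and functions $r,v\in C^\infty(\overline D)$ such that
\[
r>0\ \text{ in }D,\qquad r=0\ \text{ on }\partial D,\qquad \|r-b\|_{C^2(\overline D)}\le\delta_1 .
\]
Here $\delta_1\ll\delta_0$ is fixed, depending only on $b$. Inside $D$, the function $r$ is strictly monotone along the lines of the collar. Hence $\partial D$ is a graph over $\partial\Omega$ with bounded $C^2$ norm, and $r\approx\dist(\cdot,\partial D)$, uniformly over all states. A \emph{solution} is a smooth solution of \eqref{euler} whose value at each time is a state, with $D=\Omega_t$.

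For $\mu>-1$ and integers $n\ge0$ we set
\[
\|f\|_{n,\mu}^2=\sum_{|\beta|\le n}\int_Dr^{\mu+n}|\partial^\beta f|^2\,dx,\qquad
\|(s,w)\|_{\cH^n}^2=\alpha\|s\|^2_{n,\alpha-1}+\|w\|_{n,\alpha}^2 .
\]
For even $n$ these are the spaces of \cite{IT,DIT}. The size of a state is measured by
\[
M_n=\|(q,v)\|_{\cH^n}.
\]

\subsection{The main results}
We begin with the uniform bounds.

\begin{theorem}[Uniform existence]\label{t:uniform}
There is $N_0=N_0(d,\kappa)$ with the following property. Given $N\geq N_0$ and $M>0$, there are $T,K,\eps_0>0$ such that, for $0<\eps\le\eps_0$, every state with $M_N\le M$ generates a unique solution on $[0,T]$, and
\[
\sup_{[0,T]}M_N\le K .
\]
In particular $(q,v)$ is bounded in $C^3(\overline\Omega_t)$, and $\partial\Omega_t$ stays within $O(\eps)$ of $\partial\Omega$.
\end{theorem}

After rescaling time and velocity, this is a lifespan bound for the system with unit Mach number: \emph{perturbations of size $\eps$ of the equilibrium $(b,0)$ remain smooth and of size $O(\eps)$ up to time $T/\eps$.}

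Let $H$ be the closure in $L^2(\Omega,b^\alpha dx)$ of the fields $b^{-\alpha}\zeta$, where $\zeta\in C_c^\infty(\Omega;\R^d)$ and $\dv\zeta=0$. Let $P$ be the orthogonal projection onto $H$.

\begin{theorem}[The limit for general data]\label{t:limit}
Let $(r^\eps,v^\eps)$ be a family of solutions given by Theorem~\ref{t:uniform}, with $v^\eps(0)\rightharpoonup v_0$ in $L^2_{loc}(\Omega)$. Then for each $\Omega'\Subset\Omega$, as $\eps\to0$,
\[
v^\eps\overset{*}{\rightharpoonup}u\ \text{ in }L^\infty((0,T)\times\Omega'),\qquad
(r^\eps,\curl v^\eps)\to(b,\curl u)\ \text{ uniformly on }[0,T]\times\Omega'.
\]
Here $u$ is the unique solution of \eqref{anelastic} in $C([0,T];H)\cap L^\infty(0,T;C^1(\overline\Omega))$ with $u(0)=Pv_0$.
\end{theorem}

For strong convergence we must compare flows on different domains. We extend $r$ by zero, and for $r\ge0$, $R\in\R$ we set
\[
\Phi(r,R)=\frac{\alpha}{\alpha+1}r^{\alpha+1}-r^\alpha R+\frac1{\alpha+1}R_+^{\alpha+1}\ \ge0 .
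\]
Given a smooth solution $(u,\pi)$ of \eqref{anelastic}, we fix smooth extensions of $u$ and $\pi$ to $\R^d$ and define
\[
\D(t)=\frac12\int_{\Omega_t}r^\alpha|v-u|^2\,dx+\eps^{-2}\int_\U\Phi(r,b)\,dx .
\]

\begin{theorem}[The limit for well-prepared data]\label{t:prepared}
Let $T_*<\infty$, and let $(u,\pi)\in C^\infty([0,T_*]\times\overline\Omega)$ solve \eqref{anelastic}. Let $N\ge N_0$, and consider initial states with $M_N\le M$ and $\D(0)\to0$ as $\eps\to0$. Then for small $\eps$ the solutions exist on all of $[0,T_*]$, with $M_N$ bounded independently of $\eps$. Moreover,
\[
\sup_{[0,T_*]}\D\lesssim\D(0)+\eps^2,\qquad \sup_{[0,T_*]}\|(q,v-u)\|_{\cH^{N-1}}\to0 .
\]
\end{theorem}

For example, the data $(r,v)=(b,u(0))$ has $\D(0)=0$, and then the error $\D^{1/2}$ is $O(\eps)$. We do not treat self-gravitation, we make no attempt to minimize $N_0$, and in Theorem~\ref{t:limit} we do not describe the oscillating part of $v^\eps$.

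\subsection{Historical comments}
The low Mach number limit of smooth flows was first justified by Ebin \cite{Eb} and by Klainerman and Majda \cite{KM}. For fixed bounded domains, Schochet \cite{Sc} combined estimates for time derivatives with estimates for the vorticity; see also \cite{MS,Al} for ill-prepared non-isentropic flows. Our energy is a degenerate, free boundary version of this construction. For a \emph{liquid}, whose density is positive at the free surface, the incompressible limit was obtained in \cite{LL,DL}.

The anelastic model goes back to Ogura and Phillips \cite{OP}, and the lake equations are derived formally in \cite{CHL}. The limit was justified for viscous flows by Masmoudi \cite{Ma} and by Feireisl, M\'alek, Novotn\'y and Stra\v skraba \cite{FMNS}, and for inviscid flows by Bresch and M\'etivier \cite{BM10}. The last of these is the closest earlier result. In all three the background density is bounded away from zero, and there is no free boundary. The limit system itself has been studied with vanishing density, in \cite{BM06,LNP} for lakes and in \cite{LT} for viscous flows.

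For a \emph{gas} in physical vacuum, local well-posedness is due to Coutand and Shkoller \cite{CS}, who also use time derivatives in their energy, and to Jang and Masmoudi \cite{JM}. The Eulerian theory was developed in \cite{IT,DIT}; for more recent work on other models see \cite{LiuLuo,Zh}. The one dimensional shoreline problem is treated in \cite{LM}. All these results concern the acoustic time scale. The global results in \cite{HJ,DHL,LZ} rely on expansion or damping, and neither is available for a confined gas.

\subsection{Outline of the paper}
Section~\ref{s:spaces} contains the weighted inequalities and a multilinear estimate. Section~\ref{s:linear} treats the linearized equation and the transition operator $L$. In Section~\ref{s:unique} we derive an identity for the distance between two flows, which gives uniqueness. The uniform energy estimates are proved in Section~\ref{s:energy}. Solutions are constructed in Section~\ref{s:exist}, and the limit is taken in Section~\ref{s:limit}. Apart from standard facts, the only result we import is the force-free local theory of \cite{IT}, stated as Theorem~\ref{t:IT}.

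\subsection{Notation}
Implicit constants, and nondecreasing functions denoted by $C(\cdot)$, may depend on $d,\kappa,b$ and the regularity index. Unless stated otherwise, they do not depend on $\eps$ or on the state. The matrix $\curl w$ has entries $\partial_iw_j-\partial_jw_i$, and $L^2(r^p)=L^2(D,r^pdx)$.

\section{Function spaces}\label{s:spaces}

\subsection{Embeddings and interpolation}
Integrating by parts along the lines of the collar gives Hardy's inequality
\begin{equation}\label{hardy}
\int_D r^pf^2\,dx\lesssim\int_D r^{p+2}(f^2+|\nabla f|^2)\,dx,\qquad p>-1 .
\end{equation}

\begin{lemma}\label{l:embed}
Let $f\in C^\infty(\overline D)$ and $\mu>-1$.
\begin{enumerate}[label=\alph*)]
\item If $p>-1$, $|\beta|\le n$ and $2|\beta|-p\le n-\mu$, then $\|\partial^\beta f\|_{L^2(r^p)}\lesssim\|f\|_{n,\mu}$.
\item There is an integer $k_*=k_*(d,\kappa)\ge3$ such that
\begin{align*}
\|\partial^\beta f\|_{L^\infty}&\lesssim\|f\|_{n,\alpha}&&\text{if }2|\beta|\le n-k_*,\\
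\|r^{k_*}\partial^\beta f\|_{L^\infty}&\lesssim\|f\|_{n,\alpha}&&\text{if }2|\beta|\le n+k_*\text{ and }|\beta|\le n-k_* .
\end{align*}
\item For $n\ge2$ and small $\eta>0$,
\[
\|f\|_{n-1,\mu}\le C\eta^{1/2}\|f\|_{n,\mu}+C_\eta\|f\|_{L^2(\{r>\eta/2\})}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For a), apply \eqref{hardy} $n-|\beta|$ times and use that $r$ is bounded.

For b), let $m=\lfloor d/2\rfloor+1$ and take $k_*\geq 2m+\alpha$. The first bound follows from $H^m(D)\subset L^\infty$ and a). For the second, Sobolev's inequality on balls of radius comparable to $r(x)$ gives
\[
\|r^{k_*}\partial^\beta f\|_{L^\infty}\lesssim\sum_{i\le m}\|r^{k_*+i-d/2}\nabla^i\partial^\beta f\|_{L^2},
\]
and a) applies to each term.

For c), on $\{r<\eta\}$ use $r^{\mu+n-1}\le\eta r^{\mu+n-2}$ and a). On $\{r\ge\eta\}$ use the usual interpolation inequality on balls of radius comparable to $\eta$.
\end{proof}

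In particular the norms $\|\cdot\|_{n,\mu}$ increase with $n$, up to constants, and $\|g\|_{n-1,\alpha}\lesssim M_n$.

\subsection{A multilinear estimate}

\begin{lemma}\label{l:multi}
There is $n_0=n_0(d,\kappa)$ such that the following holds for $n\ge n_0$. If $f\in\M(o,\nu)$ and $a\geq0$ is a real number, with $o-2a\le n-2$ and $\nu\le n-1$, then
\[
\|r^af\|_{0,\alpha}\le C(M_{n-1})(1+M_n).
\]
\end{lemma}

\begin{proof}
We may take $f$ to be a monomial, and absorb its power of $r$ into $r^a$. Let its factors be $f_1,f_2,\dots$, with orders $o_1\ge o_2\ge\dots\geq0$. Lemma~\ref{l:embed} gives three bounds for a single factor, for large $n$:
\begin{align*}
\|r^{a'}f_i\|_{0,\alpha}&\lesssim M_n&&\text{if }a'\ge0,\ o_i-2a'\le n-2,\\
\|f_i\|_{L^\infty}&\lesssim M_{n-1}&&\text{if }o_i\le n-k_*-4,\\
\|r^{k_*}f_i\|_{L^\infty}&\lesssim M_{n-1}&&\text{if }o_i\le n-1 .
\end{align*}
The first one uses that the count of $f_i$ is at most $n-1$.

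The order of a factor is at most twice its count, so $\sum o_i\le2n-2$. Hence $o_2\le n-1$ and $o_3\le2n/3$, and $f_3,f_4,\dots$ are bounded in $L^\infty$. If $o_2\le n-k_*-4$, then $f_2$ is also bounded, and we apply the first estimate to $r^af_1$. Otherwise
\[
2a\ge o_1+o_2-(n-2)\ge n-2k_*-6\ge2k_* ,
\]
and
\[
o_1-2(a-k_*)\le n-2-o_2+2k_*\le3k_*+2\le n-2 .
\]
In this case we place $r^{k_*}f_2$ in $L^\infty$ and $r^{a-k_*}f_1$ in $L^2(r^\alpha)$.
\end{proof}

We fix $N_0>n_0$ so large that $M_{N_0-1}$ controls the $C^3$ norm of $(q,v)$.

\section{The linearized equation}\label{s:linear}

\subsection{The energy estimate}
Up to terms of order zero, the linearization of \eqref{qv} is
\begin{equation}\label{lin}
D_ts+\eps^{-1}\Lambda w=f_1,\qquad D_tw+\eps^{-1}\nabla s=f_2 .
\end{equation}
The first equation in \eqref{euler} implies, for smooth $f$ and $p>-1$,
\begin{equation}\label{transport}
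\frac d{dt}\int_{\Omega_t}r^pf\,dx=\int_{\Omega_t}r^p\big(D_tf+(1-\kappa p)f\dv v\big)\,dx .
\end{equation}

\begin{lemma}\label{l:lin}
Suppose that $(r,v)$ satisfies the first equation in \eqref{euler}. Then smooth solutions of \eqref{lin} obey
\[
\frac d{dt}\|(s,w)\|_{\cH^0}^2\le\kappa\|\dv v\|_{L^\infty}\|(s,w)\|^2_{\cH^0}+2\|(s,w)\|_{\cH^0}\|(f_1,f_2)\|_{\cH^0}.
\]
\end{lemma}

\begin{proof}
Use \eqref{transport} with $p=\alpha-1$ and $p=\alpha$. The singular terms add up to
\[
-2\eps^{-1}\int\dv(r^\alpha sw)\,dx=0.\qedhere
\]
\end{proof}

\subsection{The transition operator}
We need elliptic estimates at every integer level, with constants that depend on $r$ only through its $C^2$ norm. The first one involves $\Lambda$.

\begin{lemma}\label{l:first}
For every state and every $w\in C^\infty(\overline D;\R^d)$,
\[
\|w\|_{1,\alpha}\lesssim\|\Lambda w\|_{0,\alpha-1}+\|\curl w\|_{0,\alpha+1}+\|w\|_{0,\alpha}.
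\]
\end{lemma}

\begin{proof}
Summing over repeated indices and integrating by parts twice, we get
\begin{multline*}
\int r^{\alpha+1}\big((\dv w)^2-\partial_iw_j\partial_jw_i\big)\\
=-(\alpha+1)\int\Big(2r^\alpha(w\cdot\nabla r)\dv w+\alpha r^{\alpha-1}(w\cdot\nabla r)^2+r^\alpha\nabla^2r(w,w)\Big).
\end{multline*}
Completing the square on the right yields
\[
\int r^{\alpha+1}\big(\partial_iw_j\partial_jw_i+\kappa(\dv w)^2\big)
=(\alpha+1)\int\big(\alpha r^{\alpha-1}(\Lambda w)^2+r^\alpha\nabla^2r(w,w)\big).
\]
It remains to note that $\partial_iw_j\partial_jw_i=|\nabla w|^2-\frac12|\curl w|^2$.
\end{proof}

The second one is a version of the coercivity bounds in \cite{IT,DIT}. Higher derivatives of $r$ enter it only through the remainder
\[
\mathsf R_m(w)=\sum_{m/2\le k\le m}\ \sum_{\substack{\beta,\beta'\ne0\\|\beta|+|\beta'|\le k+1}}\big\|r^{k-m/2}\,|\partial^{\beta'}g|\,|\partial^\beta w|\big\|_{0,\alpha}.
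\]

\begin{proposition}\label{p:elliptic}
For every $m\ge0$, every state and every $w\in C^\infty(\overline D;\R^d)$,
\begin{equation}\label{elliptic}
\|w\|_{m+2,\alpha}\lesssim\|Lw\|_{m,\alpha}+\|\curl w\|_{m+1,\alpha+1}+\|w\|_{m+1,\alpha}+\eps\mathsf R_m(w).
\end{equation}
\end{proposition}

\begin{proof}
Denote the right side by $\Gamma$. For $\lfloor m/2\rfloor\le k\le m$ let $p=p_k=\alpha+2k-m$. For a given $k$, call a function \emph{negligible} if its $L^2(r^p)$ norm is $O(\Gamma)$, and write $\equiv$ for equality modulo such functions. By Lemma~\ref{l:embed}a), the following are negligible:
\[
\nabla^kLw,\qquad\nabla^k\curl w,\qquad r\nabla^{k+1}\curl w,\qquad\nabla^{\le k}w,\qquad r\nabla^{k+1}w .
\]
So are the products $\eps\,\partial^{\beta'}g\,\partial^\beta w$ with $\beta,\beta'\ne0$ and $|\beta|+|\beta'|\le k+1$. When $k=(m-1)/2$ this last claim uses \eqref{hardy} once.

\medskip
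\emph{Step 1: the differentiated equation.}
For each multi-index $\tau$ with $|\tau|=k+1$, choose $l$ with $\tau_l>0$ and put $W_\tau=\partial^{\tau-e_l}w_l$. Modulo components of $\nabla^k\curl w$, the derivative $\partial_cW_\tau$ depends only on $\tau+e_c$.

Apply $\partial^{\tau-e_l}$ to $\alpha(Lw)_l$. Terms with two or more derivatives on $r=b+\eps q$ are negligible. Exchanging indices in the other terms, we obtain
\begin{equation}\label{W}
r\Delta W_\tau+\alpha\nabla r\cdot\nabla W_\tau+\sum_{i,c}\tau_i\,\partial_ir\,\partial_cW_{\tau-e_i+e_c}\equiv0 .
\end{equation}

\emph{Step 2: the lowest weight.}
Let $k=\lfloor m/2\rfloor$, so that $p\in\{\alpha-1,\alpha\}$. We claim that
\begin{equation}\label{claim}
\|\nabla^{k+1}w\|_{L^2(r^{p_k})}\lesssim\Gamma .
\end{equation}
Away from the boundary this follows from the term $\|w\|_{m+1,\alpha}$ in $\Gamma$. Cover the boundary by balls of small radius $\delta$. In each ball rotate the coordinates so that $\nabla r=\lambda e_d+O(\delta)$, with a constant $\lambda\approx1$.

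Let $\chi$ be a cutoff to such a ball, and set $f_\tau=\chi W_\tau$. Commutators with $\chi$ are negligible, with constants depending on $\delta$. Thus \eqref{W} gives
\begin{equation}\label{frozen}
r\Delta f_\tau+\lambda(\alpha+\tau_d)\partial_df_\tau+\lambda\tau_d\sum_{c<d}\partial_cf_{\tau-e_d+e_c}\equiv O(\delta|\nabla f|).
\end{equation}

In the rest of this step, norms and inner products are those of $L^2(r^p)$, and primes refer to the first $d-1$ directions. Let $Y^2=\sum_\tau\|\nabla f_\tau\|^2$. We write $\mathcal E$ for any quantity bounded by $C\delta Y^2+C_\delta(\Gamma Y+\Gamma^2)$, with $C$ independent of $\delta$. Integration by parts gives
\[
\langle r\Delta f_\tau,\partial_df_\tau\rangle
=\frac{p+1}2\int r^p\big(\partial_dr|\nabla f_\tau|^2-2\,\partial_df_\tau\,\nabla r\cdot\nabla f_\tau\big)\,dx .
\]
Hence, pairing \eqref{frozen} with $\partial_df_\tau$,
\begin{equation}\label{mult}
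\frac{p+1}2\|\nabla'f_\tau\|^2+\Big(\alpha+\tau_d-\frac{p+1}2\Big)\|\partial_df_\tau\|^2
+\tau_d\sum_{c<d}\langle\partial_cf_{\tau-e_d+e_c},\partial_df_\tau\rangle=\mathcal E .
\end{equation}

We show that $\|\nabla f_\tau\|^2=\mathcal E$ by induction on $\tau_d$. If $\tau_d\ge1$, the first two coefficients in \eqref{mult} are positive, and the sum involves a smaller value of $\tau_d$. So the Cauchy--Schwarz inequality gives the induction step. If $\tau_d=0$ and $p=\alpha-1$, both coefficients equal $\alpha/2$, which starts the induction.

It remains to treat $\tau_d=0$ and $p=\alpha$, where the second coefficient may fail to be positive. Fix $\sigma$ with $|\sigma|=k$ and $\sigma_d=0$, and write $h_c=f_{\sigma+e_c}$ for $1\le c\le d$. Adding the $d$ corresponding relations \eqref{mult} gives
\begin{multline}\label{system}
\frac{\alpha+1}2\big(\|\nabla'h'\|^2+\|\nabla'h_d\|^2+\|\partial_dh_d\|^2\big)\\
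+\frac{\alpha-1}2\|\partial_dh'\|^2+\langle\dv'h',\partial_dh_d\rangle=\mathcal E .
\end{multline}
Since $\partial_dh_c\equiv\partial_ch_d$, we have $\|\partial_dh'\|^2=\|\nabla'h_d\|^2+\mathcal E$.

Next, consider the fields $Z_c=\partial_c-(\partial_cr/\partial_dr)\partial_d$ for $c<d$. They commute, annihilate $r$, have bounded divergence, and equal $\partial_c+O(\delta)\partial_d$. Integrating the identity
\[
Z_ch_c\,Z_ah_a-Z_ah_c\,Z_ch_a=Z_c(h_cZ_ah_a)-Z_a(h_cZ_ch_a)
\]
against $r^p$, and summing over $a,c<d$, we get $\|\dv'h'\|^2\le\|\nabla'h'\|^2+\mathcal E$. Therefore the left side of \eqref{system} is at least $\frac\alpha2\|\nabla h\|^2+\mathcal E$. This starts the induction in the remaining case.

We conclude that $Y^2=\mathcal E$. Fixing $\delta$ small gives $Y\lesssim\Gamma$, and \eqref{claim} follows.

\medskip
\emph{Step 3: higher weights.}
For smooth $f$,
\[
\int r^{p+2}\big(|\nabla^2f|^2-(\Delta f)^2\big)=(p+2)\int r^{p+1}\nabla r\cdot(\Delta f\,\nabla f-\nabla^2f\,\nabla f).
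\]
Hence $\|r\nabla^2f\|_{L^2(r^p)}\lesssim\|r\Delta f\|_{L^2(r^p)}+\|\nabla f\|_{L^2(r^p)}$. By \eqref{W}, any component $f$ of $\nabla^kw$ satisfies $r\Delta f\equiv O(|\nabla^{k+1}w|)$. Since $p_{k+1}=p_k+2$, the bound \eqref{claim} for some $k\le m$ implies the same bound for $k+1$. The case $k=m+1$ gives \eqref{elliptic}.
\end{proof}

\section{The uniqueness theorem}\label{s:unique}

We compare a solution with a reference flow on a different domain by a relative energy in the sense of \cite{Da}; see \cite{GJW} for flows with vacuum. It plays the role of the distance functional in \cite{DIT}. Since $\Phi(r,R)=\int_R^r\alpha s^{\alpha-1}(s-R)\,ds$ for $R\ge0$, we have
\begin{equation}\label{Phi}
\Phi(r,R)\approx(r+R_+)^{\alpha-1}(r-R_+)^2+r^\alpha R_- .
\end{equation}

Let $(R,V)$ be smooth on $[0,T]\times\overline\U$, with $R<0$ near $\partial\U$. Define its residuals by
\[
e_1=\partial_tR+V\cdot\nabla R+\kappa R\dv V,\qquad
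e_2=\partial_tV+V\cdot\nabla V+\eps^{-2}\nabla(R-b).
\]
For a solution $(r,v)$ set
\[
\cR=\int_\U\Big(\frac12r^\alpha|v-V|^2+\eps^{-2}\Phi(r,R)\Big)dx .
\]

\begin{lemma}\label{l:relative}
We have
\[
\frac{d\cR}{dt}=-\int r^\alpha(v-V)\cdot\big((v-V)\cdot\nabla V+e_2\big)
-\eps^{-2}\int\big(\kappa\,\Phi(r,R)\dv V+(r^\alpha-R_+^\alpha)e_1\big).
\]
\end{lemma}

\begin{proof}
The conservation law $\partial_tr^\alpha+\dv(r^\alpha v)=0$ and the momentum equation give
\begin{align*}
\frac d{dt}\int\frac12r^\alpha|v-V|^2&=-\int r^\alpha(v-V)\cdot\big(\eps^{-2}\nabla(r-R)+(v-V)\cdot\nabla V+e_2\big),\\
\frac d{dt}\int\Phi(r,R)&=\int r^\alpha v\cdot\nabla(r-R)-\int(r^\alpha-R_+^\alpha)\partial_tR .
\end{align*}
Substitute $\partial_tR=e_1-V\cdot\nabla R-\kappa R\dv V$. Apart from the term with $e_1$, the coefficient of $\eps^{-2}$ in $d\cR/dt$ is
\[
\int r^\alpha(V\cdot\nabla r+\kappa R\dv V)-\int R_+^\alpha(V\cdot\nabla R+\kappa R\dv V).
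\]
After an integration by parts this equals $-\kappa\int\Phi(r,R)\dv V$.
\end{proof}

\begin{proposition}\label{p:unique}
Two solutions with the same initial state coincide.
\end{proposition}

\begin{proof}
Let $(R,V)$ be a smooth extension of the second solution, with $-R$ comparable to the distance to its domain at points outside that domain. The residuals vanish where $R\ge0$, so $|e_1|+|e_2|\le C_\eps R_-$. By Lemma~\ref{l:relative} and \eqref{Phi}, $d\cR/dt\le C_\eps\cR$. Hence $\cR=0$ at all times.
\end{proof}

\section{Energy estimates for solutions}\label{s:energy}

\subsection{Good variables and the energy functional}
With $\omega=\curl v$, define
\[
E_n=\|(q,v)\|_{\cH^0}^2+\sum_{j=1}^n\|(s_j,w_j)\|_{\cH^0}^2+\|\omega\|_{n-1,\alpha+1}^2 .
\]
This is a function of the state. Its properties come from the following algebraic lemma.

\begin{lemma}\label{l:algebra}
We have $w_0,w_1\in\M(0,0)$, $w_j\in\M(j-2,j-1)$ for $j\ge2$, and $\nabla w_j\in\M(j,j)$ for all $j\ge0$. Furthermore,
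\begin{align}
w_{j+2}&=Lw_j+(\nabla^2b)w_j+\eps F_j,&F_j&\in\M(j-1,j),&j&\ge0,\label{recurrence}\\
\curl w_j&=\eps G_j,&G_j&\in\M(j-1,j-1),&j&\ge1.\label{curlw}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{rules}, $w_1=-g$ and $w_2=Lv+(\nabla^2b)v\in\M(0,1)$. The first assertions then follow from \eqref{calculus}. We also see that $F_0=0$ and $G_1=0$.

Applying $\T$ to \eqref{recurrence} gives
\[
F_{j+1}=\T F_j+\eps^{-1}[\T,L]w_j+(v\cdot\nabla\nabla^2b)w_j .
\]
Note that
\begin{equation}\label{Tgradr}
\eps^{-1}\T\partial_lr=-\partial_lv\cdot\nabla r-\kappa\,\partial_l(r\dv v)\in\M(0,1).
\end{equation}
So $\eps^{-1}[\T,L]w_j$ is a sum of terms of the forms
\[
r\nabla v\,\nabla^2w_j,\qquad r\nabla^2v\,\nabla w_j,\qquad\nabla r\,\nabla v\,\nabla w_j .
\]
All of these lie in $\M(j,j+1)$, which proves \eqref{recurrence} by induction.

Similarly, $\curl w_{j+1}-\T\curl w_j$ is $\eps$ times a sum of terms $\nabla v\,\nabla w_j\in\M(j,j)$. This proves \eqref{curlw}.
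\end{proof}

\subsection{Energy coercivity}

\begin{proposition}\label{p:coercive}
For $n\ge N_0$ and every state,
\begin{align}
E_n^{1/2}&\le C(M_{n-1})(1+M_n),\label{upper}\\
M_n&\le C_nE_n^{1/2}+\eps\,C(M_{n-1}).\label{lower}
\end{align}
\end{proposition}

\begin{proof}
By \eqref{hardy}, $\|\Lambda w\|_{0,\alpha-1}\lesssim\|w\|_{1,\alpha}$. Lemmas~\ref{l:multi} and~\ref{l:algebra} give
\begin{equation}\label{wj}
\|w_{j+1}\|_{0,\alpha}+\|w_j\|_{1,\alpha}\le C(M_{n-1})(1+M_n),\qquad0\le j\le n-1 .
\end{equation}
Together with $\|\omega\|_{n-1,\alpha+1}\lesssim\|v\|_{n,\alpha}$, this proves \eqref{upper}.

For \eqref{lower}, we first bound the error terms. Suppose that $j+m+2\le n$, and consider
\[
\|F_j\|_{m,\alpha},\qquad\|G_j\|_{m+1,\alpha+1},\qquad\mathsf R_m(w_j).
\]
Each is bounded by a sum of norms $\|r^af\|_{0,\alpha}$, with $a\ge0$, $f\in\M(o,\nu)$ and
\[
o-2a\le j+m-1\le n-3,\qquad\nu\le j+m\le n-2 .
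\]
For the first two this follows from \eqref{calculus}. For a term in $\mathsf R_m(w_j)$ we have
\[
o-2a=(2|\beta'|-1)+(j+2|\beta|-2)-(2k-m),\qquad\nu=|\beta'|+j+|\beta|-1,
\]
and we use $|\beta|+|\beta'|\le k+1\le m+1$. The same counting applies to $\|G_j\|_{0,\alpha+1}$ for $j\le n-1$. By Lemma~\ref{l:multi}, with $n-1$ in place of $n$, all these quantities are at most $C(M_{n-1})$.

Let $\Theta=E_n^{1/2}+\eps C(M_{n-1})$. We prove by induction on $m$ that
\[
\|w_j\|_{m,\alpha}\lesssim\Theta\qquad\text{whenever }j+m\le n .
\]
The case $m=0$ is contained in the definition of $E_n$. The case $m=1$ follows from Lemma~\ref{l:first}. Here and below, $\curl w_j$ is controlled by $E_n$ if $j=0$, and by \eqref{curlw} if $j\ge1$. For the induction step, Proposition~\ref{p:elliptic} and \eqref{recurrence} give
\begin{multline*}
\|w_j\|_{m+2,\alpha}\lesssim\|w_{j+2}\|_{m,\alpha}+\|w_j\|_{m+1,\alpha}+\|\curl w_j\|_{m+1,\alpha+1}\\
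+\eps\|F_j\|_{m,\alpha}+\eps\mathsf R_m(w_j)\lesssim\Theta .
\end{multline*}
Finally, since $w_0=v$ and $w_1=-\nabla q$,
\[
M_n\lesssim\|w_0\|_{n,\alpha}+\|w_1\|_{n-1,\alpha}+\|q\|_{0,\alpha-1}\lesssim\Theta.\qedhere
\]
\end{proof}

\subsection{Energy estimates}

\begin{proposition}\label{p:energy}
Let $n\ge N_0$.
\begin{enumerate}[label=\alph*)]
\item Along any solution we have, uniformly in $\eps$,
\begin{equation}\label{growth}
\frac{dE_n}{dt}\le C(M_{n-1})(1+M_n^2).
\end{equation}
\item Let $h=h(x)$ be a smooth gradient field. Then \eqref{growth} also holds, with $C$ depending on $h$, in each of the following two cases:
\begin{itemize}
\item the force $h$ is added to the right side of the equation for $v$;
\item $r$ is frozen and $\partial_tv=h$.
\end{itemize}
\end{enumerate}
\end{proposition}

\begin{proof}
a) By \eqref{qv}, the pair $(q,v)$ solves \eqref{lin} with source $(v\cdot\nabla q,0)$. This source is bounded by $C(M_{n-1})$ in $L^\infty$, hence in $\cH^0$.

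Now let $0\le j\le n-1$. Using \eqref{recurrence} and $L+\nabla^2b=\nabla\Lambda-\eps\nabla^2q$, we find that the good variables also solve the linearized system:
\begin{equation}\label{goodeq}
\begin{aligned}
D_ts_{j+1}+\eps^{-1}\Lambda w_{j+1}&=-[D_t,\Lambda]w_j,\\
D_tw_{j+1}+\eps^{-1}\nabla s_{j+1}&=F_j-(\nabla^2q)w_j .
\end{aligned}
\end{equation}
The commutator is
\[
[D_t,\Lambda]w=w\cdot D_t\nabla r-\kappa^2r\dv v\dv w-\kappa r\,\partial_iv_l\,\partial_lw_i .
\]
By \eqref{Tgradr} it contains no negative power of $\eps$. Thus \eqref{hardy} gives
\[
\|[D_t,\Lambda]w_j\|_{0,\alpha-1}\le C(M_{n-1})\|w_j\|_{1,\alpha}.
\]
Also $F_j\in\M(n-2,n-1)$, and $\nabla^2q$ is bounded by $C(M_{n-1})$. By Lemma~\ref{l:multi} and \eqref{wj}, the sources in \eqref{goodeq} have $\cH^0$ norm at most $C(M_{n-1})(1+M_n)$. We then apply Lemma~\ref{l:lin} and \eqref{upper}.

For the vorticity, the singular term in the equation for $v$ is a gradient, so
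\begin{equation}\label{vort}
D_t\omega_{il}=-\partial_iv_c\,\omega_{cl}-\partial_lv_c\,\omega_{ic}.
\end{equation}
Hence $D_t\partial^\beta\omega\in\M(2|\beta|,|\beta|)$. For $|\beta|\le n-1$, Lemma~\ref{l:multi} with $a=n/2$ gives
\[
\|D_t\partial^\beta\omega\|_{L^2(r^{\alpha+n})}\le C(M_{n-1})(1+M_n).
\]
Now \eqref{transport} with $p=\alpha+n$ completes the proof of \eqref{growth}.

b) For a differential polynomial $f$, let $f'$ be its derivative with respect to $v$ in the direction $h$. In each monomial this replaces a factor $\partial^\beta v$ by the smooth coefficient $\partial^\beta h$. So the map $f\mapsto f'$ preserves each class $\M(o,\nu)$, and \eqref{wj} holds for $w_j'$ as well.

In the first case $D_tf=\eps^{-1}\T f+f'$. This adds the source $(0,h)$ to \eqref{qv} and the source $(-\Lambda w_j',w_{j+1}')$ to \eqref{goodeq}. It leaves \eqref{vort} unchanged, since $\curl h=0$. The new sources obey the same bounds as the old ones. In the second case they are the only contributions to $dE_n/dt$.
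\end{proof}

\section{Construction of regular solutions}\label{s:exist}

We use the following result on the force-free problem.

\begin{theorem}[Ifrim--Tataru, {\cite[Theorems 2 and 4]{IT}}]\label{t:IT}
The system
\[
D_tr+\kappa r\dv v=0,\qquad D_tv+\nabla r=0
\]
is locally well-posed for data $(r,v)\in\cH^{2k}$ with $r$ vanishing simply on the boundary, provided that $2k>d+2+\alpha$. For each such $k$, the solution can be continued as long as $r$ stays nondegenerate, the boundary does not self-intersect, and $(r,v)$ stays bounded in $C^2$.
\end{theorem}

The continuation criterion in \cite{IT} is stated in weaker norms, which are controlled by the $C^2$ norm. Since the criterion does not depend on $k$, smooth data give smooth solutions. Replacing $r$ by $\eps^{-2}r$, we may apply the theorem to \eqref{euler} with the term $\nabla b$ removed. We restore this term by a Lie--Trotter splitting.

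\begin{proposition}\label{p:local}
Let $N\ge N_0$ and $K>0$. There is $\eps_K>0$ such that, for $\eps\le\eps_K$, every state with $M_N\le K$ generates a solution on an interval $[0,\delta]$, where $\delta=\delta(N,K,\eps)>0$.
\end{proposition}

\begin{proof}
Divide $[0,\delta]$ into $m$ intervals of length $\delta/m$. On each interval we run the force-free flow. At its end we replace $v$ by $v+(\delta/m)\eps^{-2}\nabla b$. We regard this correction as the flow of $\partial_tv=\eps^{-2}\nabla b$ for a time $\delta/m$, with $r$ frozen. This produces a continuous path of states, of total length $2\delta$. Proposition~\ref{p:energy}b) applies to each piece of the path, with $h=\mp\eps^{-2}\nabla b$.

\medskip
\emph{Bounds at level $N$.}
By \eqref{upper}, initially $E_N\le K_0$, with $K_0$ depending only on $K$. Put
\[
K'=2K+2C_N(K_0+1)^{1/2}+2 .
\]
Choose $\eps_K$ so small that $M_N\le K'$ implies two things: the last term in \eqref{lower} is at most $1$, and $\|r-b\|_{C^2}\le\delta_1/2$.

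As long as $M_N\le K'$, the path stays among states. In particular the boundary remains a graph with bounded $C^2$ norm, and Theorem~\ref{t:IT} continues the force-free pieces. If $\delta$ is small in terms of $K'$ and $\eps$, then \eqref{growth} gives $E_N\le K_0+1$. By \eqref{lower} this improves the bound to $M_N\le K'/2$. So the whole path exists and satisfies $M_N\le K'$.

\medskip
\emph{Higher bounds.}
Let $n>N$, and suppose that $M_{n-1}$ is bounded along the path, uniformly in $m$. Then \eqref{lower} and \eqref{growth} give $dE_n/dt\le C(1+E_n)$. Thus $M_n$ is bounded as well. By induction all the norms $M_n$ are bounded uniformly in $m$, with the same $\delta$.

\medskip
\emph{The limit.}
Let $(r_m,v_m)$ be the approximate solution on $[0,\delta]$, and let $X_m$ be its flow map, defined on $\overline\Omega_0$. The maps $X_m(t)$ are uniformly bi-Lipschitz. The functions $X_m$, $r_m\circ X_m$ and $v_m\circ X_m$ are bounded in every $C^k(\overline\Omega_0)$. They are uniformly Lipschitz in $t$ with values in these spaces, apart from jumps of size $O(1/m)$ at the grid points.

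By the Arzel\`a--Ascoli theorem, a subsequence converges in every $C^k$, uniformly in $t$. The accumulated corrections are Riemann sums for $\eps^{-2}\int_0^t\nabla b\circ X\,dt'$. Hence the limit satisfies
\[
\partial_tX=v\circ X,\quad\partial_t(r\circ X)=-\kappa(r\dv v)\circ X,\quad\partial_t(v\circ X)=-\eps^{-2}\nabla(r-b)\circ X
\]
in integral form. These equations show that it is smooth in time, and they are equivalent to \eqref{euler}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:uniform}]
By \eqref{upper}, $E_N(0)\le K_0$, with $K_0$ depending only on $M$. Set
\[
K=2M+2C_N(K_0+1)^{1/2}+2 .
\]
On any interval $[0,t]$ on which the solution exists and $M_N\le K$, Propositions~\ref{p:energy}a) and~\ref{p:coercive} give
\[
M_N(t)\le C_N\big(K_0+t\,C(K)\big)^{1/2}+\eps\,C(K).
\]
Choose $T$ and $\eps_0\le\eps_K$ so that $TC(K)\le1$ and $\eps_0C(K)\le1$. The right side is then at most $K/2$ for $t\le T$. By continuity, the bound $M_N\le K$ persists for as long as the solution exists in $[0,T]$. Proposition~\ref{p:local} extends the solution in steps of fixed length until it reaches $T$.

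Uniqueness is Proposition~\ref{p:unique}. Finally, on $\partial\Omega_t$ we have $|b|=\eps|q|\lesssim\eps K$, which locates the boundary.
\end{proof}

\section{The anelastic limit}\label{s:limit}

\subsection{General data}

\begin{proof}[Proof of Theorem~\ref{t:limit}]
Each $\Omega'\Subset\Omega$ lies in $\Omega_t^\eps$ for all $t\le T$ once $\eps$ is small, and $(q^\eps,v^\eps)$ is bounded in $C^3$. In particular $r^\eps\to b$. Along a subsequence, $v^\eps$ converges weakly-$*$, locally in $\Omega$, to some $u\in L^\infty(0,T;W^{3,\infty}(\Omega))$.

By \eqref{vort}, $\curl v^\eps$ is uniformly Lipschitz in $(t,x)$. So it converges locally uniformly to $\curl u$. The first equation in \eqref{euler} reads
\[
v^\eps\cdot\nabla b+\kappa b\dv v^\eps=-\eps\big(\partial_tq^\eps+v^\eps\cdot\nabla q^\eps+\kappa q^\eps\dv v^\eps\big).
\]
The right side tends to zero in distributions. Hence $\dv(b^\alpha u)=0$ and $|u\cdot\nabla b|\lesssim b$.

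We next check that $u(t)\in H$ for almost every $t$. By de Rham's theorem, a field orthogonal to $H$ is a gradient $\nabla\phi\in L^2(b^\alpha)$, with $\phi\in H^1_{loc}(\Omega)$. Integrating along the collar from the interior shows that $\phi\in L^2(b^\alpha)$. Let $\chi$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Then, as $\eta\to0$,
\[
\Big|\int\chi(b/\eta)\,b^\alpha u\cdot\nabla\phi\Big|
=\Big|\int\eta^{-1}\chi'(b/\eta)\,b^\alpha(u\cdot\nabla b)\phi\Big|
\lesssim\int_{\{\eta<b<2\eta\}}b^\alpha|\phi|\to0 .
\]
So $u(t)$ is orthogonal to $H^\perp$, as claimed.

Now let $\zeta\in C_c^\infty(\Omega;\R^d)$ be divergence free. Testing the momentum equation with $\zeta$ removes all gradients, and leaves
\[
\int v^\eps(t)\cdot\zeta=\int v^\eps(0)\cdot\zeta-\int_0^t\!\!\int v_i^\eps\,(\partial_iv_l^\eps-\partial_lv_i^\eps)\,\zeta_l .
\]
The last integrand is the product of a weakly convergent and a uniformly convergent factor. Passing to the limit, we obtain
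\[
u(t)=Pv_0-\int_0^tP(u\cdot\nabla u)\,dt' .
\]
By de Rham's theorem again, this is \eqref{anelastic} with $u(0)=Pv_0$.

If $u_1,u_2$ are two solutions in the stated class, their difference $w\in H$ satisfies
\[
\frac d{dt}\int b^\alpha|w|^2=-2\int b^\alpha w\cdot(u_1\cdot\nabla w+w\cdot\nabla u_2)\le2\|\nabla u_2\|_{L^\infty}\int b^\alpha|w|^2 .
\]
Thus the limit is unique, and the whole family converges.
\end{proof}

\subsection{Well-prepared data}

\begin{proof}[Proof of Theorem~\ref{t:prepared}]
In this proof constants may also depend on $u,\pi,T_*$ and $M$.

\medskip
\emph{Step 1: the distance bound.}
Apply Lemma~\ref{l:relative} with $(R,V)=(b+\eps^2\pi,u)$. The functions $\partial_tu+u\cdot\nabla u+\nabla\pi$ and $u\cdot\nabla b+\kappa b\dv u$ vanish in $\Omega$. Hence, in $\U$,
\[
|e_1|+|e_2|\lesssim b_-+\eps^2\lesssim R_-+\eps^2 .
\]
Both $r$ and $R$ vanish simply on their zero sets, and $\alpha>0$. So $(r+R_+)^{\alpha-1}$ has bounded integral over the set $\{r+R_+>0\}$. By \eqref{Phi} and the Cauchy--Schwarz inequality,
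\begin{equation}\label{L1}
\|r^\alpha-R_+^\alpha\|_{L^1}\lesssim\Big(\int\Phi(r,R)\Big)^{1/2}\le\eps\cR^{1/2}.
\end{equation}
Since also $r^\alpha R_-\le\Phi(r,R)$, Lemma~\ref{l:relative} yields
\[
\frac{d\cR}{dt}\lesssim\cR+\eps\cR^{1/2}+\eps^4\lesssim\cR+\eps^2 .
\]

To pass from $\cR$ to $\D$, we use $\partial_R\Phi=R_+^\alpha-r^\alpha$, together with \eqref{L1} for $b$ in place of $R$. We also use the bound $\|(b+C\eps^2)_+^\alpha-(b-C\eps^2)_+^\alpha\|_{L^1(\U)}\lesssim\eps^2$. These give $|\cR-\D|\lesssim\eps\D^{1/2}+\eps^2$, and so $\cR+\eps^2\approx\D+\eps^2$. By Gronwall's inequality,
\begin{equation}\label{Dbound}
\D(t)\lesssim\D(0)+\eps^2
\end{equation}
for as long as the solution exists in $[0,T_*]$. The constant does not depend on higher norms of the solution.

\medskip
\emph{Step 2: the bootstrap.}
Let $K>M$ be a constant to be chosen, and suppose that $M_N\le K$ on $[0,t_1]\subset[0,T_*]$. On the set $\{r>\eta/2\}$ we have $\Phi(r,b)\gtrsim_\eta\eps^2q^2$, by \eqref{Phi}. Thus Lemma~\ref{l:embed}c) gives
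\begin{equation}\label{interp}
\|(q,v-u)\|_{\cH^{N-1}}\le C\eta^{1/2}(K+1)+C_\eta\D^{1/2}.
\end{equation}
Choose first $\eta$ and then $\eps$ small, depending on $K$. By \eqref{Dbound}, the right side of \eqref{interp} is then at most $1$. Hence $M_{N-1}$ is bounded on $[0,t_1]$ by a constant independent of $K$.

Now \eqref{lower} and \eqref{growth} give $dE_N/dt\le C(1+E_N)$, with $C$ independent of $K$. Therefore $M_N\le K_1$ on $[0,t_1]$, where $K_1>M$ is independent of $K$ and $t_1$.

Take $K=2K_1$. By continuity and Proposition~\ref{p:local}, for small $\eps$ the solution exists on $[0,T_*]$ and satisfies $M_N\le K$. The bound for $\D$ is \eqref{Dbound}. Letting $\eps\to0$ and then $\eta\to0$ in \eqref{interp} gives the convergence in $\cH^{N-1}$.
\end{proof}

\end{document}
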